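\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,enumitem}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\oX}{\overline X}
\newcommand{\oY}{\overline Y}
\newcommand{\SC}{\mathfrak S}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[2]{\smallskip\noindent\textsc{Step #1} (#2).}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Global regularity under the weak MTW condition]{Global regularity of optimal transport maps under the weak Ma--Trudinger--Wang condition}
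\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q22, 35B65, 35J96}
\keywords{Optimal transportation, general cost functions, boundary regularity, monotonicity formula}

\begin{abstract}
We prove that the optimal transport map between positive $C^{0,\alpha}$ densities on mutually $c$-convex $C^{1,\alpha}$ domains is a $C^{1,\alpha}$ diffeomorphism up to the boundary, for every smooth, twisted and non-degenerate cost that satisfies the weak Ma--Trudinger--Wang condition. Neither the curvature condition nor the convexity has to be strict. Without any smoothness of the boundaries, the map is H\"older continuous with every exponent below one and belongs to $W^{1,p}$ for all $p<\infty$. The main tool is a monotonicity formula for general costs, built from the world function of the Kim--McCann metric. It shows that the smallness hypothesis of $\epsilon$-regularity is met at every point.
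\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we establish Schauder regularity of optimal transport maps, up to the boundary, under the two geometric hypotheses that are known to be necessary for their continuity. These are the $c$-convexity of the domains \cite{MTW05} and the weak Ma--Trudinger--Wang (MTW) condition on the cost \cite{Loe09}.

\medskip
Our starting point is the $\epsilon$-regularity theory for general costs and H\"older continuous densities. It is due to De Philippis and Figalli \cite{DF15}, and was given a variational proof in the spirit of De Giorgi by Otto, Prod'homme and Ried \cite{OPR21}. Its smallness hypothesis holds at almost every point, which gives partial regularity. For minimal surfaces, one reaches the remaining points through a monotonicity formula and a classification of blow-ups. We provide these two ingredients for general costs. The results known so far fall into three groups.
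\begin{enumerate}[label=$\circ$]
\item For the quadratic cost, global $C^{1,\alpha}$ regularity of the map was obtained by Caffarelli \cite{Caf96} on uniformly convex domains, by Chen, Liu and Wang \cite{CLW21} on convex $C^{1,1}$ domains, and by Collins and Tong \cite{CT25} on convex $C^{1,\alpha}$ domains. The last paper introduces a monotonicity formula, and also gives every H\"older exponent below one on arbitrary convex domains.
\item Under the \emph{strict} MTW condition, the interior Schauder theory is due to Liu, Trudinger and Wang \cite{LTW10}. Boundary regularity under this condition is the subject of the recent preprint of Hong and Wang \cite{HW26}.
\item Under the \emph{weak} MTW condition, Trudinger and Wang \cite{TW09} proved global regularity for $C^2$ densities on uniformly $c$-convex $C^4$ domains. The interior estimates of \cite{LT10} also need two derivatives of the densities. For rougher densities, the map is known to be H\"older continuous with a small exponent, in the interior \cite{FKM13,GK15} and on closed manifolds \cite{OAI26}.
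\end{enumerate}
To our knowledge, even the interior $C^{1,\alpha}$ regularity for $C^{0,\alpha}$ densities was open under the weak condition.

\medskip
The obstacle is that an eccentric section has to be normalized by an eccentric affine map, and such a map need not bring the cost closer to the quadratic one. For instance,
\begin{equation}\label{eq:example}
-c(x,y)=x\cdot y+x_2^2y_1^2
\end{equation}
satisfies the weak MTW condition, and is homogeneous under $(x_1,x_2,y_1,y_2)\mapsto(t^3x_1,tx_2,ty_1,t^3y_2)$. Hence one cannot freeze the coefficients before the eccentricity is under control. We control it by an argument that works directly with the given cost.

\subsection{Main results}
Let $d\ge2$, let $X,Y\subset\RR^d$ be bounded and open, and set $b:=-c$. Indices before a comma denote derivatives in $x$, indices after it denote derivatives in $y$, and $(b^{m,n})$ is the inverse of $\nabla_{xy}b=(b_{n,m})$. We write
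\begin{gather*}
\langle\xi,\eta\rangle:=b_{i,k}\xi^i\eta^k,\qquad
R(\xi,\xi',\eta,\eta'):=(b_{ij,kl}-b_{ij,m}b^{m,n}b_{n,kl})\,\xi^i\xi'^j\eta^k\eta'^l,
\end{gather*}
and $\SC(\xi,\eta):=R(\xi,\xi,\eta,\eta)$. Our assumptions are the following, for all $(x,y)\in\oX\times\oY$:
\begin{enumerate}[label=\textbf{(C\arabic*)}]
\item\label{C1} $c$ is of class $C^\infty$ in a neighborhood of $\oX\times\oY$.
\item\label{C2} $\nabla_xb(x,\cdot)$ is injective on $\oY$, and $\nabla_yb(\cdot,y)$ is injective on $\oX$.
\item\label{C3} $\det\nabla_{xy}b(x,y)\neq0$.
\item\label{C4} The sets $\nabla_xb(x,Y)$ and $\nabla_yb(X,y)$ are convex.
\item\label{C5} At $(x,y)$, we have $\SC(\xi,\eta)\ge0$ whenever $\langle\xi,\eta\rangle=0$.
\end{enumerate}
Condition \ref{C4} is mutual $c$-convexity, and \ref{C5} is the weak MTW condition. Let $\rho_0,\rho_1$ be probability densities on $X,Y$ that are bounded away from zero and infinity. Let $T$ be the $c$-optimal map from $\rho_0$ to $\rho_1$, and let $\alpha\in(0,1)$.

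\begin{theorem}\label{thm:main}
Assume \ref{C1}--\ref{C5}. If $\rho_0\in C^{0,\alpha}(\oX)$, $\rho_1\in C^{0,\alpha}(\oY)$, and $\partial X$, $\partial Y$ are of class $C^{1,\alpha}$, then $T$ is a $C^{1,\alpha}$ diffeomorphism from $\oX$ onto $\oY$.
\end{theorem}

Our second result needs no regularity of the boundaries beyond \ref{C4}.

\begin{theorem}\label{thm:rough}
Assume \ref{C1}--\ref{C5}.
\begin{enumerate}[label=(\roman*)]
\item $T$ is a homeomorphism from $\oX$ onto $\oY$, and both $T$ and $T^{-1}$ are H\"older continuous.
\item If $\rho_0\in C^{0,\alpha}(\oX)$ and $\rho_1\in C^{0,\alpha}(\oY)$, then $T\in C^{1,\alpha}_{\rm loc}(X)$. Moreover, there is $C<\infty$ such that, with $\ell(t):=C\exp(C|\log t|^{1/2})$,
\begin{equation}\label{eq:modulus}
|T(x)-T(x')|\le|x-x'|\,\ell(|x-x'|),\qquad|\nabla T(x)|\le\ell(\dist(x,\partial X))
\end{equation}
for all $x\ne x'$ in $X$. In particular, $T\in C^{0,\beta}(\oX)\cap W^{1,p}(X)$ for all $\beta<1$ and $p<\infty$.
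\end{enumerate}
\end{theorem}

\begin{remark}
The exponent in Theorem \ref{thm:main} is optimal, since $\rho_0=\rho_1(T)|\det\nabla T|$. Without \ref{C4} or \ref{C5}, smooth positive densities may have a discontinuous optimal map \cite{MTW05,Loe09}. Besides \eqref{eq:example}, the squared distance on products of round spheres and Euclidean spaces satisfies \ref{C5} but not its strict form \cite{KM12}. In the Riemannian setting, \ref{C1} requires that $\oX\times\oY$ avoid the cut locus; we do not treat the cut locus here.
\end{remark}

\subsection{Strategy of the proofs}
From now on we assume \ref{C1}--\ref{C5}.\footnote{We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may depend on $d,c,X,Y$ and on the upper and lower bounds of the densities. From Section \ref{sec:mono} on, they may also depend on $\alpha$ and the H\"older norms of the densities. They never depend on the base point $z_0$ or on the height $h$. The threshold $h_0>0$ has the same dependence, and is decreased finitely many times.} The hypotheses are symmetric in $x$ and $y$, so every statement below has a mirror image, which we use freely.

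Let $\pi$ be the optimal coupling. By Kantorovich duality \cite[Theorem 5.10]{Vil09}, there are potentials $u=\max_{y\in\oY}(b(\cdot,y)-v(y))$ and $v=\max_{x\in\oX}(b(x,\cdot)-u(x))$ such that $\pi$ is concentrated on the zero set $\Gamma\subset\oX\times\oY$ of the Lipschitz function
\[
g(x,y):=u(x)+v(y)-b(x,y)\ge0 .
\]
We call $x$ and $y$ \emph{partners} if $(x,y)\in\Gamma$. Every point of $\oX$ and of $\oY$ has a partner.

\subsubsection{A four-point inequality}
Near the boundary, one usually works with centered sections of an extension of $u$. For a general cost, \ref{C4} and \ref{C5} give no information outside the domains. We replace centered sections by the following global form of the engulfing property.

\begin{proposition}\label{prop:four}
For all $x_0,x_1\in\oX$ and $y_0,y_1\in\oY$,
\begin{equation}\label{eq:four}
g(x_1,y_1)\lesssim g(x_1,y_0)+g(x_0,y_0)+g(x_0,y_1).
\end{equation}
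\end{proposition}

The proof compares the volume of a section with that of a polar set, in the tradition of \cite{Caf92,FKM13,GK15}. To state its consequences, fix a base point $z_0=(x_0,y_0)\in\Gamma$ and let
\begin{equation}\label{eq:beta}
\begin{split}
\beta(x,y)&:=b(x,y)-b(x,y_0)-b(x_0,y)+b(x_0,y_0)\\
&\phantom{:}=g(x,y_0)+g(x_0,y)-g(x,y)-g(x_0,y_0).
\end{split}
\end{equation}
We use $\nabla_y\beta(x,y_0)$ and $(\nabla_{xy}b(z_0))^{-1}\nabla_x\beta(x_0,y)$ as new variables $x$ and $y$, and replace $(b,u,v)$ by $(\beta,g(\cdot,y_0),g(x_0,\cdot))$. This leaves $g$ and the hypotheses unchanged. In these \emph{adapted coordinates}, $X$ and $Y$ are convex, $z_0=0$, and
\begin{equation}\label{eq:adapted}
b(x,y)=x\cdot y+O(|x|^2|y|^2),\qquad u,v\ge0,\qquad u(0)=v(0)=0 .
\end{equation}
We define the sections and their size by
\[
S_h:=\{x\in\oX:u(x)\le h\},\quad S_h^*:=\{y\in\oY:v(y)\le h\},\quad r=r(h):=\diam S_h+\diam S_h^* .
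\]

\begin{corollary}\label{cor:sections}
The set $\Gamma$ is the graph of a homeomorphism $T:\oX\to\oY$, and $T,T^{-1}$ are H\"older continuous. There is $\gamma\in(0,1)$ such that for all $z_0\in\Gamma$ and $h\le h_0$:
\begin{enumerate}[label=(\alph*)]
\item $S_h$ is convex, and $S_{\Lambda h}\subset\Lambda^{1-\gamma}S_h$ for $1\le\Lambda\le h_0/h$;
\item $r\lesssim h^\gamma$ and $T(S_h)\subset S^*_{Ch}$;
\item $\oX\cap B_{h/(Cr)}\subset S_h$; hence $S_h$ contains a ball of radius $\gtrsim h/r$, and $h\lesssim r^2$;
\item $|b|\lesssim h$ on $S_h\times S_h^*$.
\end{enumerate}
\end{corollary}

By (c), the eccentricity of $S_h$ is at most $Cr^2/h$. Our goal is therefore to show that $r(h)$ is almost $h^{1/2}$.

\subsubsection{The world function}
Kim and McCann \cite{KM10} observed that $(\xi,\eta)\mapsto2\langle\xi,\eta\rangle$ is a pseudo-Riemannian metric, whose curvature is given by $R$. Its geodesics $z(t)=(x(t),y(t))$ solve
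\begin{equation}\label{eq:geodesic}
\ddot x=-\Theta^x(\dot x,\dot x),\quad\ddot y=-\Theta^y(\dot y,\dot y),\qquad(\Theta^x)^n_{ij}:=b_{ij,m}b^{m,n},\quad(\Theta^y)^m_{kl}:=b^{m,n}b_{n,kl}.
\end{equation}
For $z$ near $z_0=0$, let $z(t)$, $t\in[0,1]$, be the short geodesic from $0$ to $z$. Synge's \emph{world function} and the radial vector field are
\[
\sigma(z):=\langle\dot x,\dot y\rangle,\qquad Z(z)=(Z^x,Z^y):=\dot z(1),
\]
where $\langle\dot x,\dot y\rangle$ does not depend on $t$. Both are smooth in a neighborhood of $0$ of uniform size, and $Z=z+O(|z|^2)$, $\nabla Z=\II+O(|z|)$. The Gauss lemma reads
\begin{equation}\label{eq:gauss}
\nabla_x\sigma\cdot\xi=\langle\xi,Z^y\rangle,\qquad\nabla_y\sigma\cdot\eta=\langle Z^x,\eta\rangle,\qquad\langle Z^x,Z^y\rangle=\sigma .
\end{equation}
For the cost \eqref{eq:example} one finds $\sigma=x\cdot y+\frac43x_2^2y_1^2$, which differs from $b$ at leading order on eccentric sections. The key observation is part (iii) below: \ref{C5} makes $\sigma$ almost concave in each variable separately.

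\begin{proposition}\label{prop:world}
Let $h\le h_0$ and $z\in S_h\times S_h^*$. Then:
\begin{enumerate}[label=(\roman*)]
\item The geodesic from $0$ to $z$ stays in $\oX\times\oY$.
\item $|\sigma(z)|\lesssim h$ and $b(z)\le\sigma(z)+Cr^2h$. In particular, $\frac12b\le\sigma\lesssim b$ on $\Gamma\cap\{b\le h_0\}$.
\item For all $\eta\in\RR^d$,
\begin{equation}\label{eq:hessian}
N(\eta):=\langle(\eta\cdot\nabla_y)Z^x,\eta\rangle\le Ch|\eta|^2+C\frac{r^2}{h}(\nabla_y\sigma\cdot\eta)^2 .
\end{equation}
\end{enumerate}
\end{proposition}

It is essential that these estimates do not involve the volume ratio $|S_h|/h^{d/2}$, for which no lower bound is available at this stage.

\subsubsection{The monotonicity formula}
For $h\le h_0/4$ we set $F:=(1-\sigma/h)_+^2$ on $\Gamma\cap\{b\le h_0\}$, and $F:=0$ on the rest of $\Gamma$. Let
\[
I(h):=\int F\,\dd\pi,\qquad J(h):=\int|z|^2F\,\dd\pi .
\]

\begin{theorem}[Monotonicity formula]\label{thm:mono}
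Let the densities be of class $C^{0,\alpha}$. There are $\lambda_0>0$ and $C_1<\infty$ such that for all $z_0\in\Gamma$, $h\le h_0/4$ and $\lambda\in[0,\lambda_0]$,
\begin{equation}\label{eq:mono}
\big(2hI'-dI\big)+\frac{\lambda}{r^2}\big((d+2)J-2hJ'\big)\le C_1(\lambda^2+r^\alpha)I .
\end{equation}
Consequently,
\begin{equation}\label{eq:round}
|S_h|\sim|S_h^*|\sim h^{d/2}\qquad\text{and}\qquad r(h)^2\lesssim h\exp\big(C|\log h|^{1/2}\big).
\end{equation}
\end{theorem}

For $\lambda=0$, \eqref{eq:mono} says that $h^{-d/2}I(h)$ is non-increasing, up to an integrable error. For $b=x\cdot y$ we have $\sigma=x\cdot y$, and this is a smoothed version of the formula of Collins and Tong \cite{CT25}. It is also analogous to the mean value inequality for maximal hypersurfaces \cite{BS82}, in line with the fact that $\Gamma$ is a maximal spacelike submanifold \cite{KMW10}. The terms in $\lambda$ bound the eccentricity directly, so that we do not have to study tangent cones. The proof only needs $T$ and $T^{-1}$ to be continuous and of bounded variation.

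\subsubsection{Blow-up and Campanato iteration}
By a \emph{rescaling} of the problem we mean a combination of the following operations: affine changes of the adapted coordinates $x$ and $y$; multiplying $(b,u,v)$, or $\pi$, by a positive constant; adding a polynomial of degree at most two in $x$ to both $b$ and $u$, or one in $y$ to both $b$ and $v$.

\begin{definition}\label{def:close}
Let $H=\RR^d$ or $H=\{x_d>0\}$. A rescaled problem is \emph{$\epsilon$-close to the model on $H$} if the following holds. If $H=\RR^d$, both $X$ and $Y$ contain $B_8$, and we put $\varphi_0=\varphi_1=0$. Otherwise, $X$ and $Y$ coincide in $B_8$ with $\{x_d>\varphi_0(x')\}$ and $\{y_d>\varphi_1(y')\}$, where $\varphi_0(0)=0$. In both cases, with all variables restricted to $B_8$,
\begin{gather*}
\mathcal D:=\|b-x\cdot y\|_{C^3}+\sum_{i=0,1}\big(\|\rho_i-1\|_{C^{0,\alpha}}+\|\varphi_i\|_{C^{1,\alpha}}\big)\le\epsilon,\\
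\mathcal E:=\sup_{\oX\cap B_8}\big|u-\tfrac12|x|^2\big|+\sup_{\oY\cap B_8}\big|v-\tfrac12|y|^2\big|\le\epsilon .
\end{gather*}
\end{definition}

Thanks to \eqref{eq:round}, the cost and the boundaries become flat in every blow-up. The limit is then identified by the J\"orgens--Calabi--Pogorelov theorem.

\begin{proposition}\label{prop:blowup}
Let the densities be of class $C^{0,\alpha}$. Let $(x_k,y_k)\in\Gamma$ be base points, let $h_k\to0$, and let $r_k$ be the corresponding sizes $r(h_k)$. Assume that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $\dist(x_k,\partial X)/r_k\to\infty$ and $\dist(y_k,\partial Y)/r_k\to\infty$;
\item $x_k\in\partial X$, and both boundaries are of class $C^{1,\alpha}$.
\end{enumerate}
Then along a subsequence there are matrices $A_k$, with $|A_k^{-1}|+h_k|A_k|=O(r_k)$, such that the rescaling
\begin{equation}\label{eq:rescale}
\hat x=A_kx,\qquad\hat y=h_k^{-1}A_k^{-T}y,\qquad(\hat b,\hat u,\hat v)=h_k^{-1}(b,u,v),
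\end{equation}
with a suitable multiple of $\pi$, is $o(1)$-close to the model. Here $H=\RR^d$ in case (i), and $H=\{x_d>0\}$ in case (ii).
\end{proposition}

The last ingredient is an $\epsilon$-regularity result. Its interior case is a version of \cite{DF15,OPR21}. At the boundary, Chen and Figalli \cite{CF15} treat general costs on $C^{2,\alpha}$ domains, and Miura and Otto \cite{MO21} treat the quadratic cost on $C^{1,\alpha}$ domains. We need general costs on $C^{1,\alpha}$ domains. The proof, by harmonic approximation, is short because we already know that $T(\partial X)=\partial Y$.

\begin{proposition}\label{prop:eps}
There are $\epsilon_0,\theta\in(0,1)$, depending only on $d$ and $\alpha$, with the following property. Suppose that the problem is $\epsilon$-close to the model on $H$, with $\epsilon\le\epsilon_0$, and let $s_k:=\theta^k/2$. Then for every $k\ge0$ there is a rescaling that is $C\epsilon\theta^{k\alpha}$-close to the same model, and for which
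\[
\hat x=s_k^{-1}L_kx,\qquad\hat u(\hat x)=s_k^{-2}(u(x)-p_k(x)).
\]
Here $|L_k-\II|\lesssim\epsilon$, and $p_k$ is a polynomial of degree at most two with coefficients $O(\epsilon)$. In particular, $P_k:=p_k+\frac12|L_kx|^2$ satisfies
\begin{equation}\label{eq:campanato}
\sup_{\oX\cap B_{\theta^k}}|u-P_k|\lesssim\epsilon\,\theta^{k(2+\alpha)} .
\end{equation}
\end{proposition}

Sections \ref{sec:four}--\ref{sec:eps} contain the proofs of these statements, in the above order. Theorems \ref{thm:main} and \ref{thm:rough} are deduced in Section \ref{sec:global}.

\section{The four-point inequality}\label{sec:four}

By \ref{C1}--\ref{C3} and compactness, the maps in \ref{C2} are uniformly bi-Lipschitz. A curve $x_t$ is a \emph{$y$-segment} if $\nabla_yb(x_t,y)$ is affine in $t$, that is, if $\ddot x=-\Theta^x(\dot x,\dot x)$ with $y$ frozen. By \ref{C4}, any $x_0,x_1\in\oX$ are joined by a $y$-segment in $\oX$, with $|\dot x|\sim|x_1-x_0|$. A set is \emph{$y$-convex} if it is convex in the coordinates $\nabla_yb(\cdot,y)$, and we dilate such a set in these coordinates. Projecting $\eta$ onto the hyperplane $\langle\xi,\cdot\rangle=0$, we obtain from \ref{C5} that
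\begin{equation}\label{eq:mtw}
\SC(\xi,\eta)\ge-C|\langle\xi,\eta\rangle|\,|\xi|\,|\eta|\qquad\text{on }\oX\times\oY .
\end{equation}

We first record a quantitative form of Loeper's maximum principle; compare \cite{Loe09,KM10,GK15}.

\begin{lemma}\label{lem:convex}
Let $y,y'\in\oY$, let $x_t$ be a $y$-segment, and let $f(t):=b(x_t,y')-b(x_t,y)$. At every time with $x_t\in\oX$,
\begin{equation}\label{eq:ode}
f''\ge-C|\dot x|\,|y'-y|\,|f'| .
\end{equation}
Suppose that $x_t\in\oX$ for all $t\in[0,1]$, and let $\kappa:=C|x_1-x_0|$. Then $f$ is a convex function of a parameter $\tau(t)$ with $\tau(0)=0$, $\tau(1)=1$ and $e^{-\kappa}\le\tau'\le e^\kappa$.
\end{lemma}

\begin{proof}
Fix $t$, and let $y_s$ be the $x_t$-segment from $y$ to $y'$. Put
\[
\phi(s):=b_{ij}(x_t,y_s)\dot x^i\dot x^j+b_i(x_t,y_s)\ddot x^i .
\]
The last term is affine in $s$, and $\phi''(s)=\SC(\dot x,\dot y_s)$. Since $x_t$ is a $y$-segment, $\phi'(0)=0$. Hence
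\[
f''(t)=\phi(1)-\phi(0)=\int_0^1(1-s)\SC(\dot x,\dot y_s)\,\dd s .
\]
As $\langle\dot x,\dot y_s\rangle=f'(t)$ for all $s$, \eqref{eq:ode} follows from \eqref{eq:mtw}. Thus $f''+af'\ge0$ with $a:=\kappa\operatorname{sign}f'$. If $\tau'$ is proportional to $\exp(-\int_0^ta)$, then $f'/\tau'$ is non-decreasing.
\end{proof}

Note that $\tau\sim t$ and $1-\tau\sim1-t$. Choosing for $y'$ a partner of $x_t$, we find that along a $y$-segment
\begin{equation}\label{eq:gconvex}
g(x_t,y)\le(1-\tau)g(x_0,y)+\tau g(x_1,y)\qquad\text{for some }\tau\in[0,1]\text{ with }\tau\lesssim t .
\end{equation}
In particular, the sublevel sets of $g(\cdot,y)$ are $y$-convex. For a compact set $K\subset\oX$, let $\Gamma(K)$ be the set of partners of points of $K$. Since $\pi$ is concentrated on $\Gamma$, the bounds on the densities give
\begin{equation}\label{eq:mass}
|K|\lesssim|\Gamma(K)| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:four}]
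Let $h>0$ be an upper bound for the three terms on the right-hand side of \eqref{eq:four}. Define $\beta$ by \eqref{eq:beta}, where now $(x_0,y_0)$ need not belong to $\Gamma$. It suffices to prove $\beta(x_1,y_1)\ge-Ch$. The set
\[
S:=\{x\in\oX:g(x,y_0)\le2h\}
\]
is $y_0$-convex, contains $x_0$ and $x_1$, and has positive volume. Let $S'$ be its dilation by $\frac12$ about its centroid.

\step{1}{Partners of the core} We claim that there is a constant $C_0\ge3$ such that
\begin{equation}\label{eq:core}
|\beta(\cdot,y)|\le C_0h\quad\text{on }S,\qquad\text{for all }y\in\Gamma(S').
\end{equation}
Let $x\in S'$ be a partner of $y$, and put $f:=\beta(\cdot,y)-\beta(x,y)$. By \eqref{eq:beta}, $f\le g(\cdot,y_0)\le2h$ on $S$. Given $x'\in S$, the $y_0$-segment from $x'$ to $x$ can be prolonged within $S$ by the fraction $\frac1{2d+1}$ of its length. Here we use that a convex body $K$ with centroid $0$ contains $-K/d$. Lemma \ref{lem:convex} on the prolonged segment yields
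\[
0=f(x)\le(1-\tau)f(x')+2\tau h\qquad\text{with }1-\tau\gtrsim1 .
\]
So $|f|\lesssim h$ on $S$. Since $\beta(x_0,y)=0$, the claim follows.

\step{2}{The polar set} We claim that
\[
U:=\{y\in\oY:\beta(\cdot,y)\le C_0h\text{ on }S\}\qquad\text{satisfies}\qquad|U|\lesssim|S| .
\]
By Lemma \ref{lem:convex}, $U$ is $x_0$-convex. It contains $y_0$, and also $y_1$, because $\beta(\cdot,y_1)\le3h$ on $S$. Let $U'$ be the dilation of $U$ about $y_0$ by a small constant factor. As $\beta(\cdot,y_0)=0$, Lemma \ref{lem:convex} gives $\beta<h$ on $S\times U'$.

Suppose that some $y\in U'$ has a partner $x\notin S$. The $y$-segment from $x_0$ to $x$ then contains a point $x'$ with $g(x',y_0)=2h$. By \eqref{eq:gconvex}, $g(x',y)\le g(x_0,y)$. Thus \eqref{eq:beta} gives $\beta(x',y)\ge2h-g(x_0,y_0)\ge h$, a contradiction. Hence all partners of $U'$ lie in $S$, and $|U|\lesssim|U'|\lesssim|S|$ by the mirror image of \eqref{eq:mass}.

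\step{3}{Conclusion} Suppose that $\beta(x_1,y_1)=-Mh$ with $M$ large. Let $U_t\subset U$ be the dilation of $U$ by $t\in(0,1)$ about $y_1$. By Lemma \ref{lem:convex},
\[
\beta(x_1,\cdot)\le-C^{-1}(1-t)Mh+C_0h\qquad\text{on }U_t .
\]
The right-hand side is below $-C_0h$ for some $t$ with $1-t\lesssim1/M$. For this $t$, \eqref{eq:core} shows that $\Gamma(S')\subset U\setminus U_t$. Therefore
\[
|S|\lesssim|S'|\lesssim|U\setminus U_t|\lesssim\frac{|U|}M\lesssim\frac{|S|}M ,
\]
which means that $M\lesssim1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sections}]
We use adapted coordinates. By \eqref{eq:gconvex}, $S_h$ is convex, and $S_{\Lambda h}\subset C\Lambda S_h$ for all $\Lambda\ge1$. Inequality \eqref{eq:four} gives $g(x,y)\lesssim u(x)+v(y)$, which implies (d). Applied to the points $(x,y)\in\Gamma$ and $(0,0)\in\Gamma$, it also gives
\begin{equation}\label{eq:symmetry}
u(x)\sim v(y)\qquad\text{for }(x,y)\in\Gamma .
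\end{equation}

\step{1}{Proof of (a)} We argue as in \cite{FM04}. Let $x\in\oX$ with $|x|\le r_0$, and let $\phi(t):=u(tx)$. Let $t\in(0,1)$ be a point of differentiability of $\phi$, and let $y$ be a partner of $tx$. Then $s\mapsto\phi(s)-b(sx,y)$ is minimal at $s=t$. So Lemma \ref{lem:convex} and \eqref{eq:symmetry} give
\[
t\phi'(t)\ge e^{-Cr_0}b(tx,y)=e^{-Cr_0}\big(\phi(t)+v(y)\big)\ge\frac{\phi(t)}{1-\gamma},
\]
provided that the constants $r_0$ and $\gamma$ are small. Hence
\begin{equation}\label{eq:decay}
u(tx)\le t^{\frac1{1-\gamma}}u(x)\qquad\text{for }t\in[0,1],\ x\in\oX,\ |x|\le r_0 .
\end{equation}
This yields (a) as soon as $S_{h_0}\subset B_{r_0}$, which follows from the next step.

\step{2}{Proof of (b)} The convex set $\oX\cap B_{r_0}$ contains a ball of radius $\gtrsim1$. By \eqref{eq:decay}, $S_h$ contains a ball of radius $\gtrsim h^{1-\gamma}$. Let $y\in S_h^*$. On this ball we have $|b(\cdot,y)|\lesssim h$ by (d), and
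\[
|\nabla_xb(\cdot,y)|=|\nabla_xb(\cdot,y)-\nabla_xb(\cdot,0)|\sim|y| .
\]
Following the gradient flow of $b(\cdot,y)$ from the center, we get $h^{1-\gamma}|y|\lesssim h$. By symmetry, $r\lesssim h^\gamma$. For $(x,y)\in\Gamma$ we conclude that $|y|\lesssim v(y)^\gamma\lesssim u(x)^\gamma\lesssim|x|^\gamma$, and likewise $|x|\lesssim|y|^\gamma$. As $z_0$ is arbitrary, $\Gamma$ is the graph of a bi-H\"older homeomorphism. The inclusion in (b) is \eqref{eq:symmetry}.

\step{3}{Proof of (c)} Since partners are unique, $u\in C^1(\oX)$ and $\nabla u(x)=\nabla_xb(x,T(x))$. By (b),
\begin{equation}\label{eq:gradient}
|\nabla u|\lesssim r\qquad\text{on }S_h .
\end{equation}
Integrating along rays from $0$ proves (c).
\end{proof}

By invariance of domain, $T(X)=Y$ and $T(\partial X)=\partial Y$.

\section{The world function}\label{sec:world}

\begin{proof}[Proof of Proposition \ref{prop:world}]
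Part (i) is Lemma \ref{lem:geodesic} in the appendix. For the other parts, let $\|\cdot\|$ be the norm on $\RR^{2d}$ with unit ball
\[
D:=(S_h-S_h)\times(S_h^*-S_h^*).
\]
By Corollary \ref{cor:sections}, $\diam D\lesssim r\lesssim h^\gamma$ and $\|\cdot\|\lesssim h^{-1}|\cdot|$.

\step{1}{The coefficients in the norm of the sections} Write $\Theta(e,e):=(\Theta^x(\xi,\xi),\Theta^y(\eta,\eta))$ for $e=(\xi,\eta)$. We claim that for fixed $\Lambda$ and small $h$, at all points of $\Lambda D$,
\begin{equation}\label{eq:tame}
|\nabla^jb(e_1,\dots,e_j)|\le C_\Lambda h\|e_1\|\cdots\|e_j\|\quad(j\le4),\qquad\|\Theta(e,e)\|\le C_\Lambda\|e\|^2 .
\end{equation}
The first estimate is Lemma \ref{lem:poly} applied to $b/h$ on $S_h\times S_h^*$.

For the second, let $m(x,x',y)$ be the midpoint of the $y$-segment from $x$ to $x'$. Near the origin, this is the smooth function defined by
\[
2\nabla_yb(m,y)=\nabla_yb(x,y)+\nabla_yb(x',y).
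\]
Let $x,x'\in S_h$ and $y\in S_h^*$. Then $g(x,y)+g(x',y)\lesssim h$ by \eqref{eq:four}, and so $g(m,y)\lesssim h$ by \eqref{eq:gconvex}. Using \eqref{eq:four} again, $u(m)\lesssim g(m,y)+v(y)\lesssim h$. Thus $\|(m,0)\|\lesssim1$ on $S_h\times S_h\times S_h^*$. Differentiating the defining equation twice shows that
\[
\frac{\dd^2}{\dd s^2}\Big|_{s=0}m(x-s\xi,x+s\xi,y)=\Theta^x(\xi,\xi).
\]
So Lemma \ref{lem:poly} bounds $\Theta^x$, and $\Theta^y$ is treated in the same way.

\step{2}{The geodesic in the norm of the sections} We claim that
\begin{equation}\label{eq:geobound}
\|z(t)\|+\|\dot z(t)\|\lesssim1\qquad\text{for }t\in[0,1].
\end{equation}
Consider the Picard iterates for \eqref{eq:geodesic}. That is, $z_{(0)}(t)=tz$, and $z_{(n+1)}$ joins $0$ to $z$ and solves $\ddot z_{(n+1)}=-\Theta|_{z_{(n)}}(\dot z_{(n)},\dot z_{(n)})$. By \eqref{eq:tame} and induction, $\|z_{(n)}\|+\|\dot z_{(n)}\|\le C_n$. In the Euclidean $C^1$ norm, the iteration is a contraction with ratio $Cr$. The distance from $z_{(n)}$ to the geodesic in this norm is therefore at most $(Cr)^{n+1}$. For a fixed $n\ge1/\gamma$ this is $O(h)$, and \eqref{eq:geobound} follows.

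Since $\SC(\xi,\eta)=b_{ij,kl}\xi^i\xi^j\eta^k\eta^l-b_{n,kl}\Theta^x(\xi,\xi)^n\eta^k\eta^l$, we infer from \eqref{eq:tame} and \eqref{eq:geobound} that along the geodesic
\begin{equation}\label{eq:small}
|\sigma|+|\nabla_xb\cdot\dot x|+|\nabla_yb\cdot\dot y|+|\SC(\dot x,\dot y)|\lesssim h .
\end{equation}

\step{3}{Proof of (ii)} We have
\[
\frac{\dd^2}{\dd t^2}b(z(t))=2\sigma+\big(b_{ij}\dot x^i\dot x^j+b_i\ddot x^i\big)+\big(b_{,kl}\dot y^k\dot y^l+b_{,k}\ddot y^k\big).
\]
The first bracket is the second derivative of $b(\cdot,y(t))$ along the $y(t)$-segment through $x(t)$ with velocity $\dot x(t)$. We apply \eqref{eq:ode} with $y=y(t)$ and $y'=0$, which is allowed by (i). Since $b(\cdot,0)=0$, the bracket is at most $Cr^2|\nabla_xb\cdot\dot x|\lesssim r^2h$. The second bracket is symmetric. As $b$ and $\nabla b$ vanish at $0$, integration gives $b(z)\le\sigma+Cr^2h$. On $\Gamma$ we have $b=u+v$, so there we may take $h=b(z)$.

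\step{4}{Jacobi fields} Let $|\eta|=1$, and let $(P,Q)$ be the Jacobi field with values $(0,0)$ at $t=0$ and $(0,\eta)$ at $t=1$. We use parallel frames of the two factors in which $\langle\cdot,\cdot\rangle$ is the Euclidean product. Lengths in these frames are comparable to the original ones. The velocities $\dot x$ and $\dot y$ become constant vectors $\xi$ and $\zeta$, with $|\xi|+|\zeta|\lesssim r$ and $\xi\cdot\zeta=\sigma$. Define matrices $A,B,E$, depending on $t$, by
\[
A:=R(\xi,\xi,\cdot,\cdot),\qquad B:=R(\cdot,\cdot,\zeta,\zeta),\qquad EP:=R(P,\xi,\zeta,\cdot).
\]
Then $A$ and $B$ are symmetric, $E\xi=A\zeta$ and $E^T\zeta=B\xi$. The connection $\Theta^x$ is flat for frozen $y$, and $\langle(\eta\cdot\nabla_y)\Theta^x(\xi,\xi'),\eta'\rangle=R(\xi,\xi',\eta,\eta')$. Hence the Jacobi equations are
\begin{equation}\label{eq:jacobi}
P''=EP-AQ,\qquad Q''=E^TQ-BP .
\end{equation}
Since $|A|\lesssim|\xi|^2$ and $|B|+|E|\lesssim r^2$, they imply $|Q|\lesssim1$ and $|P|\lesssim|\xi|^2$. Moreover $N(\eta)=P'(1)\cdot Q(1)$. In the derivative of $P'\cdot Q-P\cdot Q'$, the terms with $E$ cancel, so that
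\begin{equation}\label{eq:index}
N(\eta)=\int_0^1\big(P\cdot BP-Q\cdot AQ\big)\,\dd t .
\end{equation}
We may assume $\xi\ne0$, since otherwise $P=0$.

Let $\Pi$ be the orthogonal projection onto $\xi^\perp$. By (i) and \ref{C5}, $A_0:=\Pi A\Pi\ge0$. Treating $B$ in the same way, we can write
\[
A=A_0+\xi\otimes a+a\otimes\xi,\qquad B=B_0+\zeta\otimes\tilde a+\tilde a\otimes\zeta,
\]
with $0\le A_0,B_0\le Cr^2\II$ and $|a|+|\tilde a|\lesssim r$. From \eqref{eq:small} we get
\begin{equation}\label{eq:diag}
\zeta\cdot A_0\zeta+\xi\cdot B_0\xi\lesssim h .
\end{equation}
We introduce
\[
\mathcal A^2:=\int_0^1Q\cdot A_0Q,\quad\mathcal B^2:=\int_0^1P\cdot B_0P,\quad\mathcal M:=\sup_t\big(|\xi\cdot Q|+|\zeta\cdot P|\big),\quad\mu:=|\nabla_y\sigma\cdot\eta| .
\]
Then $\mathcal M\lesssim r$, and \eqref{eq:index} gives
\begin{equation}\label{eq:N}
N(\eta)\le\mathcal B^2-\mathcal A^2+Cr\mathcal M .
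\end{equation}

\step{5}{Proof of (iii)} We first estimate $\mathcal M$. By \eqref{eq:jacobi},
\[
(\zeta\cdot P)''=\xi\cdot BP-\zeta\cdot AQ=-(\xi\cdot Q)'' .
\]
The boundary values of $\zeta\cdot P$ and $\xi\cdot Q$ vanish, except for $|\xi\cdot Q(1)|=\mu$; see \eqref{eq:gauss}. By the Cauchy--Schwarz inequality for $A_0$, together with \eqref{eq:small} and \eqref{eq:diag},
\[
|\zeta\cdot AQ|\lesssim h^{1/2}(Q\cdot A_0Q)^{1/2}+h+r^2\mathcal M .
\]
The analogous bound holds for $\xi\cdot BP$. Absorbing $r^2\mathcal M$, we find
\begin{equation}\label{eq:M}
\mathcal M\lesssim\mu+h+h^{1/2}(\mathcal A+\mathcal B).
\end{equation}

To estimate $\mathcal B$, write $P=p\,\xi+\Pi P$, where $|p|\lesssim1$. Since $E\xi=A\zeta$,
\[
(\Pi P)''=\Pi E\,\Pi P+\Pi A(p\,\zeta-Q).
\]
For any vector $V$ we have $|\Pi AV|\lesssim r(V\cdot A_0V)^{1/2}+r|\xi\cdot V|$. Since $\Pi P$ vanishes at both ends, this yields $\sup|\Pi P|\lesssim r(h^{1/2}+\mathcal A+\mathcal M)$. By \eqref{eq:diag},
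\begin{equation}\label{eq:B}
\mathcal B\lesssim h^{1/2}+r\sup|\Pi P|\lesssim h^{1/2}+r^2(\mathcal A+\mathcal M).
\end{equation}
Inserting \eqref{eq:B} into \eqref{eq:M} gives $\mathcal M\lesssim\mu+h+h^{1/2}\mathcal A$. Inserting it into \eqref{eq:N} gives, for small $r$,
\[
N(\eta)\le-\tfrac12\mathcal A^2+C(h+r\mathcal M)\le-\tfrac12\mathcal A^2+C\big(h+r\mu+h^{1/2}\mathcal A\big).
\]
Young's inequality now implies \eqref{eq:hessian}.
\end{proof}

\section{The monotonicity formula}\label{sec:mono}

We begin with the first derivatives of $T$. The function $u$ is semi-convex, and $T$ is a smooth function of $(x,\nabla u)$. So $T$ is continuous and of bounded variation in $X$, and the classical chain rule applies to it \cite[Theorem 3.96]{AFP00}. The matrix-valued measure
\[
w:=\nabla^2u-\nabla_{xx}b(x,T(x))\,\dd x=\nabla_{xy}b\,\nabla T
\]
is symmetric and non-negative. We set $W:=(\nabla_{xy}b)^{-1}w\,(\nabla_{xy}b)^{-T}\ge0$. For a $C^1$ vector field $V(x,y)\in\RR^d$, the chain rule reads
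\begin{equation}\label{eq:chain}
\dv\big[V(x,T(x))\big]=\tr\nabla_xV\,\dd x+q:W,\qquad q(\eta):=\langle(\eta\cdot\nabla_y)V,\eta\rangle .
\end{equation}
Let $W^*$ be the corresponding measure for $T^{-1}$, and mark the densities of absolutely continuous parts by the index $a$. By Alexandrov's theorem, at $\pi$-a.e.\ point both $T$ and $T^{-1}$ are differentiable, with mutually inverse derivatives. There we have $W^*_a=w_a^{-1}$, and thus for all $\omega_x,\omega_y\in\RR^d$,
\begin{equation}\label{eq:amgm}
\omega_y\cdot W_a\omega_y+\omega_x\cdot W_a^*\omega_x\ge2\,\omega_y\cdot(\nabla_{xy}b)^{-1}\omega_x .
\end{equation}
By Corollary \ref{cor:sections}(c), the perimeter of the convex set $S_h$ is $\lesssim\frac rh|S_h|$. The divergence theorem for $\nabla u$, together with \eqref{eq:gradient} and $h\lesssim r^2$, therefore gives
\begin{equation}\label{eq:bv}
\tr W(\operatorname{int}S_h)\lesssim\frac{r^2}h|S_h| .
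\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mono}]\leavevmode

\step{1}{The size of $I$ and $J$} By Proposition \ref{prop:world}(ii), $F$ vanishes on $\Gamma\cap\{u+v\ge2h\}$. By the same statement and \eqref{eq:symmetry}, $F\ge\frac14$ at the points of $\Gamma$ with $x\in S_{h/C}$ or $y\in S^*_{h/C}$. Sections of comparable heights have comparable volumes and diameters. Every convex body $K$ satisfies $\int_K|x|^2\gtrsim(\diam K)^2|K|$. Hence
\begin{equation}\label{eq:IJ}
I\sim|S_h|\sim|S_h^*|,\qquad J\sim r^2I .
\end{equation}
The first estimate in \eqref{eq:tame}, at the origin and with $j=2$, shows that $|x\cdot y|\lesssim h$ on $D$. By John's lemma, $|S_h||S_h^*|\lesssim h^d$. Thus
\begin{equation}\label{eq:upper}
I(h)\lesssim h^{d/2}.
\end{equation}

\step{2}{The first variation in $X$} Fix $h$. On the support of $F$ we have $|z|\lesssim r$. We choose $\lambda_0$ so small that
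\[
\Psi:=1-\lambda\frac{|z|^2}{r^2}\in[\tfrac12,1]
\]
there. Let $G:=\frac2h(1-\sigma/h)_+$ on $\{F>0\}$, and $G:=0$ elsewhere. Then $\nabla F=-G\nabla\sigma$ and $F\le hG\le2$. We consider the field $V:=\Psi FZ^x$ along the graph of $T$. It is continuous on $\oX$ and of bounded variation. By Proposition \ref{prop:world}(i), $Z^x$ is the terminal velocity of a curve in the convex set $\oX$. Its outer normal component on $\partial X$ is therefore non-negative, and
\begin{equation}\label{eq:flux}
\int_X\dv\big[V(x,T(x))\big]\ge0 .
\end{equation}
By \eqref{eq:gauss}, the two terms in \eqref{eq:chain} are
\begin{align*}
\tr\nabla_xV&=(d+O(r))\Psi F-\Psi G\sigma+F\,\nabla_x\Psi\cdot Z^x,\\
q(\eta)&=\Psi FN(\eta)-\Psi G(\nabla_y\sigma\cdot\eta)^2+F(\nabla_y\Psi\cdot\eta)(\nabla_y\sigma\cdot\eta).
\end{align*}
The first one is bounded. In the second one we complete the square. On $\{F>0\}$, let
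\[
\omega=(\omega_x,\omega_y):=\nabla\sigma-\frac{F}{2\Psi G}\nabla\Psi,\qquad\text{so that}\qquad|\omega-\nabla\sigma|\lesssim\frac{\lambda h}r .
\]
Using \eqref{eq:hessian} at height $2h$, we obtain
\[
q(\eta)\le-(1-Cr^2)\Psi G(\omega_y\cdot\eta)^2+Ch\Big(1+\frac{\lambda^2}{r^2}\Big)|\eta|^2 .
\]
By \eqref{eq:bv} and \eqref{eq:IJ}, the last term contributes at most $C(r^2+\lambda^2)I$ to \eqref{eq:flux}. The first term is non-positive, so we may discard the singular part of $W$ in it. Finally, $\rho_0=(1+O(r^\alpha))\rho_0(0)$ on $S_{2h}$. Altogether,
\begin{equation}\label{eq:oneside}
\int\Psi G\,\omega_y\cdot W_a\omega_y\,\dd\pi\le\int\big(d\Psi F-\Psi G\sigma+F\,\nabla_x\Psi\cdot Z^x\big)\dd\pi+C(\lambda^2+r^\alpha)I .
\end{equation}
Here a factor $1-Cr^\alpha$ on the left-hand side was moved into the error, which is possible because the right-hand side is $O(I)$.

\step{3}{Proof of \eqref{eq:mono}} We add \eqref{eq:oneside} to its mirror image. By \eqref{eq:amgm}, \eqref{eq:gauss} and $h\lesssim r^2$, the sum of the two integrands on the left is at least
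\[
2\Psi G\,\omega_y\cdot(\nabla_{xy}b)^{-1}\omega_x=2\Psi G\sigma-F\,\nabla\Psi\cdot Z+O(\lambda^2)
\]
on $\{F>0\}$. It follows that
\[
\int\Psi(2G\sigma-dF)\,\dd\pi-\int F\,\nabla\Psi\cdot Z\,\dd\pi\le C(\lambda^2+r^\alpha)I .
\]
Now $h\,\partial_hF=G\sigma$ and $\nabla\Psi\cdot Z=-2\lambda|z|^2/r^2+O(r)$. This gives \eqref{eq:mono}.

\step{4}{Proof of \eqref{eq:round}} Let $\delta(h):=d-2hI'/I+C_1r^\alpha$. Taking $\lambda=0$ in \eqref{eq:mono} shows $\delta\ge0$, and $I'\ge0$ shows $\delta\lesssim1$. Let $h_1:=h_0/4$, so that $I(h_1)\sim J(h_1)\sim1$. Since $r\lesssim h^\gamma$,
\[
0\le\int_h^{h_1}\delta(s)\frac{\dd s}s=2\log\frac{I(h)}{h^{d/2}}+O(1).
\]
Together with \eqref{eq:upper}, this proves that $I(h)\sim h^{d/2}$ and that the integral is $O(1)$. We now choose $\lambda$ in \eqref{eq:mono} to be a small multiple of $\delta^{1/2}$, or let $\lambda\downarrow0$ if $\delta=0$. In view of $J\sim r^2I$, we get
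\[
d+2-\frac{2hJ'}J\le C\delta^{1/2}.
\]
By integration and the Cauchy--Schwarz inequality,
\[
2\log\frac{J(h)}{h^{(d+2)/2}}\le C+C\int_h^{h_1}\delta(s)^{1/2}\frac{\dd s}s\lesssim|\log h|^{1/2}.
\]
Since $r^2\sim J/I$, the proof is complete.
\end{proof}

\section{Blow-up}

\begin{proof}[Proof of Proposition \ref{prop:blowup}]
We pass to subsequences without further mention, and often drop the index $k$.

\step{1}{The rescaled data} By John's lemma, there is $A$ with $B_1\subset A(S_h-S_h)\subset B_d$. Then $|A^{-1}|\lesssim r$, and $|A|\lesssim r/h$ by Corollary \ref{cor:sections}(c). Since $|x\cdot y|\lesssim h$ on $D$, both rescaled sections $\hat S_1$ and $\hat S_1^*$ lie in a fixed ball $B_C$. By \eqref{eq:round}, $|\det A|\sim h^{-d/2}$, so the two rescaled densities are comparable. After multiplying $A$ by a number $\sim1$, and $\pi$ by a constant, both densities equal $1$ at the origin.

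On every fixed ball, $\hat\rho_i-1=O(r^\alpha)$ in $C^{0,\alpha}$, and $\hat b-\hat x\cdot\hat y=O(r^4/h)$ in $C^3$ by \eqref{eq:adapted}. In case (i), $\hat X$ and $\hat Y$ eventually contain every ball. In case (ii), let $\phi$ be a local $C^{1,\alpha}$ defining function of $X$ with $|\nabla\phi(0)|=1$. Then $\hat\phi:=\phi\circ A^{-1}/|A^{-T}\nabla\phi(0)|$ defines $\hat X$, has unit gradient at $0$, and satisfies
\[
[\nabla\hat\phi]_\alpha\lesssim|A^{-1}|^{1+\alpha}|A|\lesssim r^{2+\alpha}/h .
\]
The same holds for $\hat Y$. All these errors tend to zero by \eqref{eq:round}. So $\hat X$ and $\hat Y$ converge to sets $H$ and $H^*$. In case (i), both are $\RR^d$. In case (ii), they are half-spaces $\{x\cdot\nu>0\}$ and $\{y\cdot\nu^*>0\}$, and the boundaries converge locally in $C^{1,\alpha}$.

\step{2}{Compactness} Fix $\varrho\ge1$. We claim that $\hat u\le M$ on $\hat X\cap B_\varrho$ for some $M=M(\varrho)$ and all large $k$. If this fails for some $M\ge1$, then by convexity of $\hat X$ there is $x\in B_\varrho$ with $\hat u(x)=M$. Its partner satisfies $|y|\lesssim M^{1-\gamma}$, by Corollary \ref{cor:sections}(a),(b). For large $k$ we get
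\[
M\le\hat u(x)+\hat v(y)=\hat b(x,y)\le C\varrho M^{1-\gamma}+1 ,
\]
which is false if $M$ was chosen large enough.

Consequently $\hat u,\hat v,\hat T,\hat T^{-1}$ are locally uniformly bounded. Moreover, $\nabla\hat u=\hat T+o(1)$ and $\nabla^2\hat u\ge-o(1)\II$ locally. Hence $\hat u$ and $\hat v$ converge locally uniformly to non-negative convex functions $u_\infty$ on $\overline H$ and $v_\infty$ on $\overline{H^*}$. They vanish at $0$ and satisfy $u_\infty(x)+v_\infty(y)\ge x\cdot y$, and the set $\{u_\infty<1\}$ is bounded. The couplings converge locally weakly to a measure concentrated on $\{u_\infty+v_\infty=x\cdot y\}$. Its marginals are the Lebesgue measures on $H$ and $H^*$, because $\hat T$ and $\hat T^{-1}$ are locally bounded. So $\nabla u_\infty$ pushes the first of these forward to the second.

\step{3}{Obliqueness and reflection} Consider case (ii). Since $\nabla u_\infty\in H^*$ a.e., $u_\infty$ is non-decreasing in the direction $\nu^*$. If $\nu\cdot\nu^*\le0$, the ray $\{-t\nu^*:t\ge0\}$ lies in $\overline H$, and $u_\infty$ vanishes on it. This contradicts the boundedness of $\{u_\infty<1\}$. Hence $\nu\cdot\nu^*>0$.

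We can thus choose $L$ with $|\det L|=1$ that maps $\nu^\perp$ onto $e_d^\perp$ and $\nu^*$ to a positive multiple of $e_d$. Replacing $A_k$ by $LA_k$, we have $H=H^*=\{x_d>0\}$. The even extension of $u_\infty$ across $\{x_d=0\}$ is convex, and its gradient preserves the Lebesgue measure on $\RR^d$.

\step{4}{Classification} In both cases we now have a convex function on $\RR^d$ whose gradient preserves the Lebesgue measure. Almost every slope of a convex function is attained at no more than one point. So $\det\nabla^2u_\infty=1$ in the sense of Alexandrov. The J\"orgens--Calabi--Pogorelov theorem states that every such entire convex solution is a quadratic polynomial; see \cite{CL03} and \cite[Chapter 4]{Fig17} for weak solutions. Hence $u_\infty=\frac12|\tilde Lx|^2$ with $\tilde L$ symmetric, positive definite and of determinant one. In case (ii), $\tilde L$ preserves $H$, because $u_\infty$ is even in $x_d$. Replacing $A_k$ by $\tilde LA_k$, we obtain $u_\infty=\frac12|x|^2$. The limit coupling is then concentrated on the diagonal, so $v_\infty=\frac12|y|^2$.
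\end{proof}

\section{One-step improvement and $\epsilon$-regularity}\label{sec:eps}

In this section, constants depend only on $d$ and $\alpha$. We first note that, for small $\mathcal E+\mathcal D$,
\begin{equation}\label{eq:linfty}
|y-x|\lesssim(\mathcal E+\mathcal D)^{1/2}\qquad\text{if }(x,y)\in\Gamma\text{ and }x\in B_7\text{ or }y\in B_7 .
\end{equation}
Indeed, $g(x,y)=\frac12|x-y|^2+O(\mathcal E+\mathcal D)$ when both variables lie in $B_8$. For $x\in\oX\cap B_7$, the set $\{g(x,\cdot)\le C(\mathcal E+\mathcal D)\}$ is connected by \eqref{eq:gconvex}. It contains $T(x)$ and a point at distance $O(\mathcal D)$ from $x$. It misses the sphere of radius $C'(\mathcal E+\mathcal D)^{1/2}$ about $x$ if $C'$ is large. This proves \eqref{eq:linfty}.

\begin{lemma}[Harmonic approximation]\label{lem:harmonic}
For every $\tau>0$ there is $\kappa>0$ with the following property. If $\mathcal E\le\epsilon\le\kappa$ and $\mathcal D\le\kappa\epsilon$, then there is a harmonic function $\Phi$ on $B_1$, with $|\Phi|\le1$, such that
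\[
\sup_{\oX\cap B_{1/2}}\big|u-\tfrac12|x|^2-\epsilon\Phi\big|+\sup_{\oY\cap B_{1/2}}\big|v-\tfrac12|y|^2+\epsilon\Phi\big|\le\tau\epsilon .
\]
If $H$ is the half-space, $\Phi$ is even in $x_d$.
\end{lemma}

\begin{proof}
We argue by compactness. Consider a sequence of problems with $\epsilon\to0$ and $\mathcal D=o(\epsilon)$. Let
\[
\psi:=\epsilon^{-1}\big(u-\tfrac12|x|^2\big),\qquad\psi^*:=\epsilon^{-1}\big(v-\tfrac12|y|^2\big),
\]
so that $|\psi|,|\psi^*|\le1$. By \eqref{eq:linfty}, on $\oX\cap B_3$ we have
\begin{equation}\label{eq:displacement}
T(x)-x=\epsilon\nabla\psi+O(\mathcal D).
\end{equation}

\step{1}{Subsolution property} The Jacobian equation $|\det\nabla T|=\rho_0/\rho_1(T)$, valid a.e., gives $\det w_a\ge1-C\mathcal D$. By the inequality of arithmetic and geometric means, $\Delta\psi\ge-o(1)$ in $X\cap B_3$ as a measure. If $x\in\partial X\cap B_3$, then $T(x)\in\partial Y$, so $x_d$ and $T_d(x)$ are $O(\mathcal D)$. The outer normal there is $n=-e_d+O(\mathcal D)$. So \eqref{eq:displacement} gives $n\cdot\nabla\psi=o(1)$. Testing with $\chi^2(\psi+1)$, where $\chi$ is a cut-off function, we obtain
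\begin{equation}\label{eq:caccioppoli}
\int_{X\cap B_2}|\nabla\psi|^2\lesssim1 .
\end{equation}
The same holds for $\psi^*$. After flattening the boundaries and passing to a subsequence, $\psi\to\Phi$ and $\psi^*\to\Phi^*$ weakly in $W^{1,2}(H\cap B_1)$ and strongly in $L^2$.

\step{2}{The limits} Let $\chi\in C_c^\infty(B_1)$. From $\int_X\chi(T)\rho_0=\int_Y\chi\rho_1$ we get $\int_X(\chi(T)-\chi)=O(\mathcal D)$. By Taylor's formula, \eqref{eq:displacement} and \eqref{eq:caccioppoli},
\[
\int_X\nabla\chi\cdot\nabla\psi=O(\mathcal D/\epsilon+\epsilon).
\]
Hence $\int_H\nabla\chi\cdot\nabla\Phi=0$. So $\Phi$, or its even extension, is harmonic in $B_1$. Next, $g(x,T(x))=0$ means that
\[
\psi(x)+\psi^*(T(x))=-\frac1{2\epsilon}|T(x)-x|^2+o(1),
\]
which tends to zero in $L^1(X\cap B_2)$. Multiplying by $\chi(T)\rho_0$ and integrating shows that $\Phi^*=-\Phi$.

\step{3}{Uniform convergence} In $X\cap B_{7/8}$ we have $\Delta(\psi-\Phi)\ge-o(1)$, and $n\cdot\nabla(\psi-\Phi)=o(1)$ on $\partial X$. Adding $o(1)(|x|^2+4x_d)$, we obtain a subsolution of the homogeneous Neumann problem that tends to zero in $L^2$. We flatten the boundary, reflect, and apply the local maximum principle \cite[Theorem 8.17]{GT01}. This gives $\psi\le\Phi+o(1)$ on $\oX\cap B_{3/4}$. Likewise, $\psi^*\le-\Phi+o(1)$ on $\oY\cap B_{3/4}$.

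For $x\in\oX\cap B_{1/2}$, choose $y\in\oY$ with $|x-y|\lesssim\mathcal D$. Then $g(x,y)\ge0$ implies
\[
\psi(x)\ge-\psi^*(y)-o(1)\ge\Phi(x)-o(1).
\]
The lower bound for $\psi^*$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eps}]\leavevmode

\step{1}{Normalization} Let $y_0:=T(0)$, which is small by \eqref{eq:linfty}. We call the problem \emph{normalized} if:
\begin{enumerate}[label=$\circ$]
\item $b-x\cdot y$ vanishes at $(0,y_0)$ together with its first two derivatives;
\item $\rho_0(0)=\rho_1(y_0)=1$;
\item in the half-space case, $\partial X$ and $\partial Y$ touch $\partial H$ tangentially at $0$ and $y_0$, respectively.
\end{enumerate}
The first property is achieved by subtracting quadratic polynomials in $x$ and in $y$, followed by a linear change of $y$. It is preserved by $(x,y)\mapsto(Lx,L^{-T}(y-m))$, if we subtract $m\cdot x$ from $b$ and $u$. We choose $m$ and $L$ to achieve the third property, as in Step 3 of the proof of Proposition \ref{prop:blowup}. We choose $\det L$ and a multiple of $\pi$ to achieve the second. All these changes are of size $O(\epsilon)$. After a dilation by $2$, we have a normalized problem that is $C\epsilon$-close to the model.

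For a normalized problem with $|y_0|\le1$, the quantity $\mathcal D$ is comparable to
\[
\mathcal H:=\sup|\nabla^3b|+\sum_{i=0,1}\big([\rho_i]_\alpha+[\nabla\varphi_i]_\alpha\big).
\]

\step{2}{One-step improvement} We claim that there are $\theta,\kappa'\in(0,1)$ with the following property. If a normalized problem satisfies $\mathcal E\le\delta\le\kappa'$ and $\mathcal H\le\kappa'\delta$, then it has a normalized rescaling with
\begin{equation}\label{eq:onestep}
\hat{\mathcal E}\le\theta^\alpha\delta,\qquad\hat{\mathcal H}\le(1+C\delta)\theta^\alpha\mathcal H .
\end{equation}
Apply Lemma \ref{lem:harmonic} with $\tau=\theta^3$ and with $\delta$ in place of $\epsilon$. Let $q=q_0+l\cdot x+\frac12x\cdot Qx$ be the second-order Taylor polynomial of $\Phi$ at $0$. Its coefficients are $O(1)$, and $\tr Q=0$. Put $L:=e^{\delta Q/2}$, so that $\det L=1$, and define
\begin{gather*}
\hat x:=\theta^{-1}Lx,\qquad\hat y:=\theta^{-1}L^{-1}(y-\delta l),\\
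(\hat b,\hat u,\hat v):=\theta^{-2}\big(b-\delta l\cdot x,\ u-\delta q_0-\delta l\cdot x,\ v+\delta q_0\big).
\end{gather*}
In the half-space case $q$ is even in $x_d$, so both maps preserve $H$. Since $\hat b-\hat x\cdot\hat y=\theta^{-2}(b-x\cdot y)$, the new problem is normalized. For $\theta\le\frac1{18}$ and small $\kappa'$, the new ball $B_8$ corresponds to a subset of $B_{9\theta}\subset B_{1/2}$, and $|\hat y_0|\le1$ by \eqref{eq:linfty}. The bound on $\hat{\mathcal H}$ follows by scaling. Moreover,
\begin{align*}
\theta^2\big(\hat u-\tfrac12|\hat x|^2\big)&=u-\tfrac12|x|^2-\delta q(x)+O(\delta^2),\\
\theta^2\big(\hat v-\tfrac12|\hat y|^2\big)&=v-\tfrac12|y|^2+\delta q(y)+O(\delta^2).
\end{align*}
Thus $\hat{\mathcal E}\le C\theta\delta+C\theta^{-2}\delta^2$. We first fix $\theta$ with $C\theta\le\frac12\theta^\alpha$, and then choose $\kappa'$ small. This proves \eqref{eq:onestep}.

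\step{3}{Iteration} Let $\delta_k:=C_2\epsilon\theta^{k\alpha}$, where $C_2$ is so large that initially $\mathcal E\le\delta_0$ and $\mathcal H\le\frac12\kappa'\delta_0$. For small $\epsilon_0$ we have $\delta_0\le\kappa'$ and $\prod_k(1+C\delta_k)\le2$. So \eqref{eq:onestep} can be iterated indefinitely, and after $k$ steps $\mathcal E+\mathcal D\lesssim\delta_k$. The bounds on $L_k$ and $p_k$ follow from $\sum_k\delta_k\lesssim\epsilon$.
\end{proof}

\section{Global regularity: Proof of Theorems \ref{thm:main} and \ref{thm:rough}}\label{sec:global}

In this section $u$ denotes the original potential, in the original coordinates. We shall verify the condition
\begin{equation}\label{eq:pointwise}
\inf_{\deg P\le2}\ \sup_{\oX\cap B_s(x_0)}|u-P|\le Ks^{2+\alpha}\qquad\text{for all }s>0 .
\end{equation}
By Campanato's theorem \cite{Cam64}, if \eqref{eq:pointwise} holds with a single $K$ for all $x_0$ in a Lipschitz subdomain of $X$, then $u$ is $C^{2,\alpha}$ on the closure of this subdomain. In that case $T$, being a smooth function of $(x,\nabla u)$, is $C^{1,\alpha}$ there.

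Call $x_0\in\oX$ \emph{$\Lambda$-regular} if some rescaling \eqref{eq:rescale} at $(x_0,T(x_0))$, with $h+h^{-1}+|A|+|A^{-1}|\le\Lambda$, is $\epsilon_0$-close to a model. At such a point, \eqref{eq:campanato} implies \eqref{eq:pointwise} with $K=K(\Lambda)$. Indeed, the polynomials $P_k$ have bounded coefficients, so the approximation property survives smooth changes of coordinates and the addition of smooth functions.

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Part (i) is contained in Corollary \ref{cor:sections}. We prove (ii).

\step{1}{Interior regularity} On a compact subset of $X$, all points are $\Lambda$-regular for a single $\Lambda$. Otherwise, this set contains points $x_k$ that are not $k$-regular. This contradicts Proposition \ref{prop:blowup}(i) with $h_k=k^{-1/2}$. Hence $T\in C^{1,\alpha}_{\rm loc}(X)$.

\step{2}{The modulus of continuity} Let $s:=|x-x_0|$ be small, and put $h:=s^2\exp(C'|\log s|^{1/2})$. If $C'$ is large, then \eqref{eq:round} and Corollary \ref{cor:sections}(c) show that $x$ belongs to the section $S_h$ at $(x_0,T(x_0))$. Thus $|T(x)-T(x_0)|\lesssim r(h)$. By \eqref{eq:round}, this is the first estimate in \eqref{eq:modulus}. By symmetry, it also holds for $T^{-1}$.

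\step{3}{The gradient bound} Let $x_k\in X$ with $s_k:=\dist(x_k,\partial X)\to0$, and put $h_k:=s_k^3$. Then $r_k\lesssim s_k^{5/4}$ by \eqref{eq:round}, whereas $\dist(T(x_k),\partial Y)\gtrsim s_k^{9/8}$ by Step 2. So Proposition \ref{prop:blowup}(i) applies. Along a subsequence, \eqref{eq:campanato} shows that $\nabla^2\hat u(0)$ is bounded, and hence so is $\nabla\hat T(0)$. Undoing \eqref{eq:rescale}, we find
\[
|\nabla T(x_k)|=O(h_k|A_k|^2)=O(r_k^2/h_k).
\]
Every sequence that tends to $\partial X$ has such a subsequence. Therefore $|\nabla T(x)|\le Cr(h)^2/h$ near $\partial X$, with $h=\dist(x,\partial X)^3$. We conclude by \eqref{eq:round}. The resulting bound lies in every $L^p(X)$ with $p<\infty$, since $X$ is a Lipschitz domain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The argument of Step 1 above, now with Proposition \ref{prop:blowup}(ii), shows that all points of $\partial X$ are $\Lambda$-regular for a single $\Lambda$. From here on, constants may depend on this $\Lambda$. In view of Theorem \ref{thm:rough}, it remains to prove \eqref{eq:pointwise} uniformly at points $x_1\in X$ close to $\partial X$.

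Let $x_0\in\partial X$ be a point nearest to $x_1$, and let $s_*:=|x_1-x_0|$. For radii $s\gtrsim s_*$, the estimate at $x_1$ follows from the one at $x_0$. For smaller radii, apply Proposition \ref{prop:eps} at $x_0$. Choose $k$ such that the image $\hat x_1$ of $x_1$ in the $k$-th rescaling satisfies $\theta/2\le|\hat x_1|\le1$. Then $\theta^k\sim s_*$ and $\dist(\hat x_1,\partial\hat X)\gtrsim1$, and the rescaled problem is $Cs_*^\alpha$-close to the model on the half-space. So for small $s_*$, a ball of radius $\sim1$ about $\hat x_1$ lies in both $\hat X$ and $\hat Y$.

We translate both variables by $\hat x_1$, subtract the resulting affine functions, and dilate by a fixed factor. This gives a problem that is $Cs_*^\alpha$-close to the model on $\RR^d$. For small $s_*$, Proposition \ref{prop:eps} applies once more, now with $\epsilon=Cs_*^\alpha$. In the original variables, \eqref{eq:campanato} bounds the left-hand side of \eqref{eq:pointwise} at $x_1$ by
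\[
Cs_*^{2}\,s_*^\alpha\,(s/s_*)^{2+\alpha}+Cs^3\lesssim s^{2+\alpha}\qquad\text{for }s\le s_*/C .
\]
The term $Cs^3$ accounts for the passage from adapted coordinates. Hence $u\in C^{2,\alpha}(\oX)$ and $T\in C^{1,\alpha}(\oX)$. By symmetry, $T^{-1}\in C^{1,\alpha}(\oY)$.
\end{proof}

\appendix
\section{Two technical lemmata}

\subsection{Smooth functions on small convex sets}

\begin{lemma}\label{lem:poly}
Let $f$ be a smooth map from a neighborhood of $0\in\RR^m$ to $\RR^n$. Let $\|\cdot\|$ be a norm on $\RR^n$ with $\|\cdot\|\lesssim h^{-1}|\cdot|$. Let $K\ni0$ be a convex body with $\diam K\lesssim h^\gamma$, and suppose that $\|f\|\lesssim1$ on $K$. Then for fixed $j,\Lambda$ and small $h$,
\[
\|\nabla^jf(z)(e_1,\dots,e_j)\|\le C_{j,\Lambda}\qquad\text{for }z\in\Lambda(K-K),\ e_1,\dots,e_j\in K-K .
\]
The constant depends on $f$ only through bounds on finitely many derivatives.
\end{lemma}

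\begin{proof}
Let $P$ be the Taylor polynomial of $f$ at $0$, of a fixed degree $k\ge\max\{j,1/\gamma\}$. For $0\le i\le j$ and $z,e_1,\dots,e_i$ as above,
\[
|\nabla^i(f-P)(z)(e_1,\dots,e_i)|\le C_\Lambda h^{\gamma(k+1)}\le C_\Lambda h .
\]
So it suffices to prove the lemma for $P$. Composing with linear forms of dual norm one, we may assume that $P$ is real-valued. By John's lemma, after a linear change of variables, $K$ contains a unit ball and has diameter at most $2m$. The claim then follows from the equivalence of norms on polynomials of degree at most $k$.
\end{proof}

\subsection{Geodesic convexity}

\begin{lemma}\label{lem:geodesic}
If $z\in\oX\times\oY$ and $|z|$ is small, the short geodesic from $0$ to $z$ stays in $\oX\times\oY$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge0$ be the least number such that
\[
\max\{\dist(x(t),\oX),\dist(y(t),\oY)\}\le\Lambda(2-t^2)\qquad\text{on }[0,1].
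\]
Suppose that $\Lambda>0$. By symmetry, we may assume that $\dist(x(t_0),\oX)=\Lambda(2-t_0^2)$ for some $t_0\in(0,1)$. Let $\bar x\in\oX$ and $\bar y\in\oY$ be points nearest to $x(t_0)$ and $y(t_0)$. Let $\nu$ be the unit vector from $\bar x$ to $x(t_0)$. Choose $p\in\RR^d$ such that
\[
\phi(x):=p\cdot\big(\nabla_yb(x,\bar y)-\nabla_yb(\bar x,\bar y)\big)\qquad\text{satisfies}\qquad\nabla\phi(\bar x)=\nu .
\]
The function $\phi$ is affine along $\bar y$-segments. Any such segment from $\bar x$ into $\oX$ starts with $\nu\cdot\dot x\le0$. So \ref{C4} gives $\phi\le0$ on $\oX$.

Let $\delta$ be the signed distance to $\{\phi=0\}$. Near $\bar x$, it is the product of $\phi$ and a smooth positive function, with uniform bounds. Its second derivative along a $\bar y$-segment with velocity $\xi$ is therefore $O(|\nabla\delta\cdot\xi||\xi|+|\delta||\xi|^2)$. Put $e(t):=\delta(x(t))$. Near $t_0$ we have
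\[
e(t)\le\dist(x(t),\oX)\le\Lambda(2-t^2),
\]
with equality at $t_0$. Hence $|e'(t_0)|\le2\Lambda$ and $e''(t_0)\le-2\Lambda$. On the other hand, by \eqref{eq:geodesic}, $\ddot x(t_0)$ differs from the acceleration of the tangent $\bar y$-segment by $O(|y(t_0)-\bar y||\dot x|^2)$. Since $|y(t_0)-\bar y|\le2\Lambda$ and $|\dot x|\lesssim|z|$, we get $|e''(t_0)|\lesssim|z|\Lambda$. For small $|z|$ this is a contradiction.
\end{proof}

\end{document}
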